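\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\title{Commuting vector fields on products and on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank of a closed manifold is the largest number of commuting, everywhere independent vector fields on it. Turiel and Wasserman showed that $\rank(M\times N)$ can exceed $\rank M+\rank N$ by one. We prove that $\rank(S^1\times S^n)=n-1$ for all $n\ge2$, and that the largest excess among $d$-dimensional products other than the torus is exactly $d-3$ for all $d\ge 3$. We show that $\rank(M\times S^n)=n+O(1)$ whenever $\chi(M)=0$, that additivity already fails for $S^2\times S^3$ and $S^3\times S^3$, and that every closed manifold is a factor of a product for which it fails. We also show that $S^7,S^{11},S^{15},\dots$ have rank at least two.
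\end{abstract}

\maketitle

\section{Introduction}

Everything is $C^\infty$. A \emph{closed} manifold is compact, connected, without boundary and of positive dimension. A \emph{commuting $k$-frame} is a $k$-tuple of commuting vector fields that are linearly independent at every point. Milnor's \emph{rank} of $M$ is the largest $k$ for which $M$ has a commuting $k$-frame. Put
\[
\delta(M,N)=\rank(M\times N)-\rank M-\rank N\ \ge 0 .
\]
Milnor asked in 1963 whether $\delta(M,N)=0$ for all closed $M$ and $N$; see \cite{No}.

\subsection*{Previous results}
Turiel and Wasserman \cite{TW} answered this negatively. Their factors are torus bundles over the circle, their products have dimension at least $5$ (at least $6$ if orientable), and all their examples have $\delta=1$. I know of no earlier example with $\delta\ge2$, and of none that is simply connected. Non-additivity is also known for the rational toral rank (Halperin; see \cite[\S3]{JL}), but that invariant gives no upper bound for Milnor's rank of the factors.

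For spheres and their products with tori, Lima \cite{Li} proved $\rank S^3=1$, Rosenberg \cite{Ro} proved $\rank(S^1\times S^2)=1$, and Garan\c con \cite{Ga} proved $\rank(T^r\times S^3)=r+1$. The theorem of Chatelet and Rosenberg \cite{CR}, recalled below, gives $\rank(T^r\times S^n)\le n+r-2$ for $n\ge2$. To my knowledge the best lower bounds were the obvious ones, $r$ for even $n$ and $r+1$ for odd $n$, and no sphere was known to have rank greater than one.

\subsection*{New results}
Let $K$ be the Klein bottle.

\begin{mainthm}\label{A}
\textup{(i)} For all $n\ge2$ and $r\ge1$,
\[
\rank(T^r\times S^n)=n+r-2,\qquad \rank(K\times S^n)=n .
\]
\textup{(ii)} Let $d\ge3$. Among all closed $M,N$ such that $M\times N$ has dimension $d$ and is not diffeomorphic to $T^d$, the maximum of $\delta(M,N)$ is exactly $d-3$. It is attained by $(S^1,S^{d-1})$ for odd $d$ and by $(K,S^{d-2})$ for even $d$.
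\end{mainthm}

So factors of ranks $1$ and $0$ can have a product of arbitrarily large rank, and $K\times S^2$ is a counterexample of dimension four. The growth of the rank is not special to these factors.

\begin{mainthm}\label{B}
If $M$ is any closed $m$-manifold with $\chi(M)=0$, then for all $n\ge 2$
\[
n-2m+1\ \le\ \rank(M\times S^n)\ \le\ n+m-2 .
\]
\end{mainthm}

The new part is the lower bound. The hypothesis is necessary, since $\rank(M\times S^n)=0$ when $\chi(M)\neq0$ and $n$ is even.

\begin{mainthm}\label{C}
Let $B$ be a closed manifold of even dimension $n\ge4$ with $\chi(B)$ even. If $n=4$, assume also that $\chi(B)\ge0$. Then the total space of every principal $T^r$-bundle over $B$, $r\ge1$, has rank at least $r+1$.
\end{mainthm}

\begin{maincor}\label{D}\leavevmode
\begin{enumerate}
\item For every closed $M$ there is a closed $N$ with $\delta(M,N)>0$.
\item $\delta(S^2,S^3)\ge1$, $\delta(S^3,S^3)\ge1$, and $\delta(S^3,S^n)\ge n-6$ for even $n$. In particular $\delta$ is unbounded on simply connected manifolds.
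\item $\rank S^n\ge2$ if and only if $n\equiv3\pmod4$ and $n\ge7$.
\end{enumerate}
\end{maincor}

We do not determine the exact ranks of $S^2\times S^3$, $S^3\times S^3$ or $S^7$.

\section{Tools}

We use standard differential topology (collars, tubular neighbourhoods, isotopy extension, the disc theorem; see \cite{Hi}), Ehresmann's theorem, the Morse--Bott lemma, and the following two results.

\smallskip
\noindent\textbf{Hopf's theorem.} Let $Y$ be a compact manifold of dimension at least $2$. Let $F\supset\p Y$ be a closed subset with connected complement, and $\xi$ a nowhere zero vector field defined near $F$. The sum of the indices of the zeros of a generic extension of $\xi$ does not depend on the extension; call it the \emph{index of $\xi$ on $Y$}. It equals $\chi(Y)$ if $\p Y$ is empty or $\xi$ is tangent to $\p Y$. If the index is zero, then some nowhere zero field on $Y$ agrees with $\xi$ near $F$.

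\smallskip
\noindent\textbf{The Chatelet--Rosenberg theorem} \cite{CR} (\cite{RRW} for $d=3$). A closed orientable $d$-manifold, $d\ge3$, of rank at least $d-1$ is homeomorphic to a fibre bundle whose base and fibre are tori.

\smallskip
Recall also that a closed manifold has positive rank exactly when its Euler characteristic vanishes, and that a closed $d$-manifold of rank $d$ is diffeomorphic to $T^d$. In particular $\rank K=1$.

\begin{lemma}\label{upper}
Let $M,N$ be closed and $d=\dim(M\times N)\ge3$. If $\rank(M\times N)\ge d-1$, then $M$ and $N$ are aspherical and $\chi(M)=\chi(N)=0$.
\end{lemma}

\begin{proof}
Apply the Chatelet--Rosenberg theorem to $M\times N$ or to its orientable double cover. It shows that $M$ is aspherical and that a subgroup of index at most $2$ in $\pi_1M$ is an extension of one finitely generated free abelian group by another. The corresponding cover of $M$ is homotopy equivalent to the total space of a fibration whose base and fibre are tori. These are not both points, because a closed manifold is not contractible. Hence $\chi(M)=0$. The same argument applies to $N$.
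\end{proof}

Since $S^n$ is not aspherical for $n\ge2$, this proves the upper bounds in Theorems \ref{A}(i) and \ref{B}.

\section{Proof of Theorem \ref{A}}\label{secA}

We cut $S^1\times S^n$ into pieces on each of which all the fields but one generate a torus action. The remaining field is supplied by Hopf's theorem.

Write $S^1=\R/2\pi\Z$. Fix $k\ge1$, $a\ge2$ and an open arc $J\subsetneq S^1$. Choose an orientation preserving embedding
\[
\varphi\colon S^1\times D^a\longrightarrow J\times\Int D^a\ \subset\ S^1\times D^a,
\]
namely a tubular neighbourhood of a small circle. Put
\[
Y=(S^1\times D^a)\setminus\Int\varphi(S^1\times D^a).
\]
Then $Y$ is connected, because $a\ge2$, and $\chi(Y)=0$ by additivity. Identify its outer and inner boundary components with $S^1\times S^{a-1}$, by the inclusion and by $\varphi$ respectively. Fix collars, and let $x$ be the $S^1$-coordinate on both collars.

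Let $V=T^k\times D^a$, with coordinates $(x_1,\dots,x_k,u)$. Let $\varphi_i\colon V\to\Int V$ act by $\varphi$ on $(x_i,u)$ and fix the other coordinates. Then
\[
Y_i:=V\setminus\Int\varphi_i(V)\cong T^{k-1}\times Y,
\]
where $T^{k-1}$ has coordinates $x_j$, $j\ne i$, and $x=x_i$ on the collars. Both boundary components of $Y_i$ are identified with $T^k\times S^{a-1}$. Let $Q$ be obtained by gluing the inner boundary of $Y_i$ to the outer boundary of $Y_{i+1}$ by the identity, for all $i\in\Z/k$. Let $H\subset Q$ be one of the gluing hypersurfaces. It is connected, two-sided and non-separating.

\begin{lemma}\label{Q}
$Q$ is diffeomorphic to $S^1\times S^{k+a-1}$.
\end{lemma}

\begin{proof}
Put $F_0=\mathrm{id}$, $F_i=\varphi_1\circ\dots\circ\varphi_i$ and $F=F_k$. The sets $F_i(V)$ are nested, and $F_{i-1}(V)\setminus\Int F_i(V)=F_{i-1}(Y_i)$. Therefore
\[
Q\cong\bigl(V\setminus\Int F(V)\bigr)\big/\bigl(q\sim F(q),\ q\in\p V\bigr).
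\]
The map $\varphi_i$ moves $x_i$ into $J$, and the other $\varphi_j$ do not change $x_i$. So $F(V)\subset J^k\times\Int D^a\cong\R^{k+a}$, and there is a smooth closed ball $D\subset\Int V$ with $F(V)\subset\Int D$.

Cut $Q$ along $\p D$, and use $F$ to replace the piece $V\setminus\Int D$ by $F(V)\setminus\Int F(D)$. This gives
\[
Q\cong\bigl(D\setminus\Int F(D)\bigr)\big/\bigl(q\sim F(q),\ q\in\p D\bigr).
\]
Identify $D$ with the unit ball. Since $F$ preserves orientation, the disc theorem gives a diffeomorphism $g$ of $D$, equal to the identity near $\p D$, with $g(F(q))=q/2$ for $q\in D$. Thus $Q$ is the shell $\{1/2\le|q|\le1\}$ with each unit vector $q$ glued to $q/2$. This is $S^1\times S^{k+a-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(i) Take $a=2$ and $k=n-1$, so that $Q\cong S^1\times S^n$. By Hopf's theorem $Y$ has a nowhere zero vector field $\xi$ equal to $\p_x$ near $\p Y$. On $Y_i=T^{k-1}\times Y$ put
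\[
X_i=\xi,\qquad X_j=\p_{x_j}\quad(j\ne i).
\]
This is a commuting $k$-frame, and it equals $(\p_{x_1},\dots,\p_{x_k})$ near $\p Y_i$. These frames fit together on $Q$, so $\rank(S^1\times S^n)\ge n-1$. Taking the product with $T^{r-1}$ gives $\rank(T^r\times S^n)\ge n+r-2$.

Now take another circle, with coordinate $x_0$. Cut $Q\times S^1$ along $H\times S^1$ and reglue by $x_0\mapsto-x_0$. Since $H$ does not separate, the result is the flat circle bundle associated with the unique nontrivial homomorphism $\pi_1Q=\Z\to\{\pm1\}$. So it is $K\times S^n$. The fields $X_1,\dots,X_k$ lift to it.

Let $y$ be the angle on $S^{a-1}=S^1$. On one side of the cut take a collar $T^{k+2}\times[0,1]$, with coordinates $(x_0,\dots,x_k,y,s)$ and the cut at $s=1$, on which $X_j=\p_{x_j}$ for $1\le j\le k$. Let $\omega(s)$ equal $0$ near $0$ and $\pi$ near $1$. Put
\[
X_0=\cos\omega(s)\,\p_{x_0}+\sin\omega(s)\,\p_y
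\]
on the collar, and $X_0=\p_{x_0}$ elsewhere. (A similar reversal is used in \cite[Lemma 1]{TW}.) Then $X_0,\dots,X_k$ is a commuting $n$-frame on $K\times S^n$. Lemma \ref{upper} gives the matching upper bounds.

(ii) Even-dimensional spheres have rank $0$, so by (i) the stated pairs have $\delta=d-3$. Conversely, let $\rho=\rank(M\times N)$. Then $\rho\le d-1$, as the product is not a torus. If $\rho=0$, then $\delta=0$. If $1\le\rho\le d-2$, then $\chi(M)\chi(N)=0$, so one factor has positive rank. If $\rho=d-1$, both factors have positive rank by Lemma \ref{upper}. In each case $\delta\le d-3$.
\end{proof}

\section{Proof of Theorem \ref{B}}

We shall realize $M\times S^n$ as a submanifold of $M\times\C^k$ that is invariant under $k$ commuting circle actions, the $i$-th being defined over an open subset of $M$. Over each point of $M$, all but at most $m$ of these actions will be defined.

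Fix a nowhere zero vector field $v$ on $M$, with flow $g_t$. We may assume $n\ge2m$. Put $k=n-m+1$, so that $k>m$.

\subsection{Covering by flow boxes}
A \emph{box} is an open set $U\subset M$ with a diffeomorphism
\[
U\cong\{(q,t)\in D\times\R:\ |t|<\ell(q)\}
\]
taking $v$ to $\p_t$. Here $D$ is an $(m-1)$-manifold without boundary, not necessarily compact or connected, and $\ell\colon D\to(0,\infty)$ is smooth. The next lemma is a flow version of the Kolmogorov--Ostrand coverings \cite{Os}.

\begin{lemma}\label{boxes}
There are boxes $U_1,\dots,U_k$ such that each point of $M$ lies outside at most $m$ of them.
\end{lemma}

\begin{proof}
For $m=1$ take the complements of $k$ distinct points. Let $m\ge2$.

We first find a finite disjoint union $\Sigma$ of closed $(m-1)$-discs transverse to $v$, and a compact set $C\subset\Int\Sigma$, with $g_{[-1,1]}(C)=M$. By compactness there are finitely many transverse closed discs $\Delta_j$, possibly intersecting, and compact sets $C_j\subset\Int\Delta_j$, such that the sets $g_{[-1/2,1/2]}(C_j)$ cover $M$. Treat them in turn. Choose $\epsilon<1/2$ so that the flow embeds $(-\epsilon,\epsilon)\times\Delta_j$. Each point of $C_j$ has a closed disc neighbourhood in $\Delta_j$ that some $g_t$, $|t|<\epsilon$, moves off all the discs already constructed. Take finitely many of these neighbourhoods whose interiors cover $C_j$, and perturb their times to be distinct. The moved discs are disjoint; add them to the collection. This gives $\Sigma$. For $C$, take the union of the correspondingly moved compact pieces of the $C_j$.

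Let $\sigma\colon\Sigma\to[0,1]$ be the squared radius on each disc, and choose $s_0<1$ with $\sigma<s_0$ on $C$. By transversality
\[
\{(q,t_2,\dots,t_m)\in\Int\Sigma\times\R^{m-1}:\ g_{t_j}(q)\in\Int\Sigma\text{ for all }j\}
\]
is a manifold of dimension $m-1$. Its image in $\R^m$ under $(\sigma(q),\sigma(g_{t_2}q),\dots,\sigma(g_{t_m}q))$ has measure zero. So we can choose $s_1,\dots,s_k\in(s_0,1)$ such that no orbit meets $m$ of the sets $\{\sigma=s_i\}$. For distinct small times $\tau_i$, the compact transversals $\Sigma_i=g_{\tau_i}(\{\sigma\le s_i\})$ are pairwise disjoint. Each of them meets every forward orbit and every backward orbit.

Let $D_i$ be the set of points of $\Int\Sigma_i$ whose first return to $\Sigma_i$ lies in $\Int\Sigma_i$. It is open, and the first return time $2\ell_i$ is smooth on it. The map $(q,t)\mapsto g_{t+\ell_i(q)}(q)$, for $q\in D_i$ and $|t|<\ell_i(q)$, is an injective local diffeomorphism. Its image is a box $U_i$. If $p\notin U_i$, then either $p\in\Sigma_i$ or the orbit of $p$ meets $\p\Sigma_i$. The first happens for at most one $i$, and the second for at most $m-1$.
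\end{proof}

Each point has a compact neighbourhood lying in all the $U_i$ that contain the point, and finitely many such neighbourhoods cover $M$. Hence there are smooth functions $\rho_i\ge0$, with compact support in $U_i$, such that
\begin{equation}\label{few}
\text{at each point of $M$, at most $m$ of $\rho_1,\dots,\rho_k$ vanish.}
\end{equation}

\subsection{Functions with annular sublevel sets}
On $\C$ use polar coordinates centred at $-5$, writing $w=-5+(5+r)e^{\mathrm i\theta}$. The origin is $(r,\theta)=(0,0)$, and the differential of $r$ there is $w\mapsto\operatorname{Re}w$.

Let $b\colon\R\to[0,1]$ be supported in $[-1/4,1/4]$ and equal to $1$ near $0$. Choose $\epsilon>0$ with $2\epsilon\le1/16$ and $2\epsilon|b'(r)|\le|r|$ for all $r$. Put
\[
h=r^2+\epsilon\, b(r)(1-\cos\theta)\qquad\text{for }r\ge-3,
\]
and extend $h$ smoothly over the disc $r\le-3$ with values at least $4$. The only zero of $h$ is a nondegenerate minimum at the origin. The following properties are immediate.
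\begin{enumerate}
\item[(h1)] $c^{-1}|w|^2\le h(w)\le c|w|^2$ for some constant $c\ge1$.
\item[(h2)] On $\{h<2\}$ we have $|r|<2$ and $r\,\p_rh\ge r^2$, and $\p_rh=0$ where $r=0$.
\item[(h3)] $\p_\theta h=0$ on $\{1/8<h<2\}$.
\end{enumerate}
Fix a smooth function $a\colon\R\to(1,2)$ with $a'<0$. Let $t_i$ be the time coordinate of $U_i$. For $\mu>0$, let $L$ be the vector field on $M\times\C^k$ with flow $(p,z)\mapsto(g_t(p),e^{-\mu t}z)$.

\begin{lemma}\label{f}
For large $\mu$ there are open sets $O_i$ with $\supp\rho_i\subset O_i\subset U_i$, and smooth functions $f_i=f_i(p,z_i)$ on $M\times\C^k$, such that:
\begin{enumerate}
\item $f_i$ lies between two positive constant multiples of $|z_i|^2$;
\item $f_i=a(t_i)\,h(e^{\mu t_i}z_i)$ for $p\in O_i$;
\item $Lf_i<0$ where $z_i\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Drop the index $i$. On $U$ let $\kappa(q,t)=\beta(q)\gamma(t/\ell(q))$. Here $\beta\colon D\to[0,1]$ and $\gamma\colon(-1,1)\to[0,1]$ have compact support, and $\gamma$ is even, equal to $1$ near $0$, and nonincreasing on $[0,1)$. Choose them so that $\kappa=1$ on an open set $O\supset\supp\rho$. Then $\kappa$ has compact support in $U$ and $t\,\p_t\kappa\le0$. Moreover there is $t_0>0$ such that $\p_t\kappa=0$ for $|t|<t_0$.

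With $w=e^{\mu t}z$, put
\[
f=(1-\kappa)|z|^2+\kappa\,a(t)h(w)
\]
over $U$, and $f=|z|^2$ elsewhere. Then (1) and (2) hold, and (3) holds outside $U$. Over $U$ we have $Lw=0$, so
\[
Lf=-2\mu(1-\kappa)|z|^2+\kappa\,a'(t)h(w)+\p_t\kappa\cdot\bigl(a(t)h(w)-e^{-2\mu t}|w|^2\bigr).
\]
The sum of the first two terms is negative for $z\neq0$. If $e^{2\mu t_0}\ge2c$, then by (h1) the last bracket is nonnegative for $t\ge t_0$ and nonpositive for $t\le-t_0$. So the last term is nonpositive.
\end{proof}

\subsection{The submanifold}
Let $\Omega=\{f_i<2\text{ for all }i\}\subset M\times\C^k$. On the part of $\Omega$ over $O_i$, let $(r_i,\theta_i)$ be the coordinates $(r,\theta)$ of $e^{\mu t_i}z_i$. By (h2) they are smooth coordinates on the $i$-th factor. The fields $\p_{r_i}$ and $\p_{\theta_i}$ are taken with $p$ and the other $z_j$ fixed.

Choose a real $(k-m)\times k$ matrix $A$ any $k-m$ of whose columns are independent, for instance $A_{\alpha i}=i^\alpha$. By \eqref{few},
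\begin{equation}\label{full}
\text{the matrix $\bigl(A_{\alpha i}\rho_i(p)\bigr)$ has rank $k-m$ for every $p\in M$.}
\end{equation}
For $1\le\alpha\le k-m$ define on $\Omega$
\[
\Phi_\alpha=\sum_iA_{\alpha i}\,\rho_i(p)\,r_i,\qquad
X_\alpha=\sum_iA_{\alpha i}\,\rho_i(p)\,\p_{\theta_i},
\]
the $i$-th terms being extended by zero outside $O_i$. By \eqref{full}, the map $\Phi=(\Phi_\alpha)$ is a submersion. So $P=\Phi^{-1}(0)$ is a manifold, and it contains $M\times\{0\}$.

The $X_\alpha$ are independent by \eqref{full}. They commute, because the $\p_{\theta_i}$ commute with one another and annihilate all functions of $p$. They also annihilate $\Phi$, so they are tangent to $P$.

Let $\psi\colon[0,\infty)\to[0,\infty)$ be smooth, with $\psi=0$ on $[0,1/2]$, $\psi'>0$ on $(1/2,\infty)$, and $\psi(1)=1$. For $s\in[0,1]$ put
\[
\psi_s(x)=(1-s)\psi(x)+sx,\qquad G_s=\sum_i\psi_s(f_i),\qquad P_s=P\cap\{G_s=1\}.
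\]

\begin{lemma}\label{regular}
$G_s|_P$ has no critical point at which $G_s>0$.
\end{lemma}

\begin{proof}
Suppose $(p,z)$ is such a point. Put $c_i=\psi_s'(f_i)\ge0$, evaluated there. There are Lagrange multipliers $\lambda_\alpha$ such that, at $(p,z)$,
\begin{equation}\label{lag}
\sum_ic_i\,df_i=\sum_\alpha\lambda_\alpha\,d\Phi_\alpha .
\end{equation}
Let $I=\{i:p\in O_i\}$. For $i\notin I$, the function $\rho_i$ vanishes near $p$.

Evaluate \eqref{lag} on $R=\sum_{i\in I}r_i\p_{r_i}$. Since $R\Phi_\alpha=\Phi_\alpha=0$, we get $\sum_{i\in I}c_ir_i\p_{r_i}f_i=0$. By (h2), $c_ir_i=0$, and hence $c_i\p_{r_i}f_i=0$, for every $i\in I$.

Now evaluate \eqref{lag} on $\p_{r_i}$ for $i\in I$. This gives $\sum_\alpha\lambda_\alpha A_{\alpha i}\rho_i(p)=0$. The same equation holds trivially for $i\notin I$, so $\lambda=0$ by \eqref{full}.

Finally evaluate \eqref{lag} on $L$, to get $\sum_ic_iLf_i=0$. All the terms are nonpositive. Since $G_s>0$, some $i$ has $\psi_s(f_i)>0$, and for this $i$ we have $c_i>0$ and $z_i\ne0$. Its term is negative by Lemma \ref{f}(3), a contradiction.
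\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
All the sets $\{G_s\le1\}$ lie in the compact subset $\{f_i\le1\text{ for all }i\}$ of $\Omega$. By Lemma \ref{regular} and Ehresmann's theorem, $P_0$ and $P_1$ are diffeomorphic compact manifolds.

If $\p_{\theta_i}f_i\neq0$ at a point of $\Omega$ over $O_i$, then $f_i\le1/4$ there by (h3), so $\psi'(f_i)=0$. Hence $X_\alpha G_0=0$, and the $X_\alpha$ restrict to a commuting $(k-m)$-frame on $P_0$.

It remains to identify $P_1$. By Lemma \ref{f}(1), the function $G_1=\sum f_i$ on $P$ has a Morse--Bott minimum along its zero set $M\times\{0\}$. By Lemma \ref{regular} it has no other critical points. So $P_1$ is the sphere bundle of the normal bundle $\nu$ of $M\times\{0\}$ in $P$. The fibre of $\nu$ at $p$ is
\[
\Bigl\{z\in\C^k:\ \sum_iA_{\alpha i}\,\rho_i(p)\,e^{\mu t_i(p)}\operatorname{Re}z_i=0\ \text{ for all }\alpha\Bigr\}.
\]
Separating real and imaginary parts gives $\nu=E\oplus\underline\R^k$, where $E$ is the kernel of a surjection of trivial bundles $\underline\R^k\to\underline\R^{k-m}$. Thus $E\oplus\underline\R^{k-m}$ is trivial, and $\nu$ is trivial of rank $k+m=n+1$.

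Therefore $P_0\cong P_1\cong M\times S^n$, and its rank is at least $k-m=n-2m+1$.
\end{proof}

\section{Proof of Theorem \ref{C}}

The key step is to find a commuting $2$-frame on $S^1\times S^n$ that is a product frame near a circle $S^1\times\{\mathrm{pt}\}$. We write $t$ for the coordinate on the first factor.

\begin{proposition}\label{standard}
For $n\ge4$ there are a commuting $2$-frame on $S^1\times S^n$ and a nowhere zero vector field $\zeta$ on a hemisphere $D^n\subset S^n$ such that the frame equals $(\p_t,\zeta)$ on $S^1\times D^n$.
\end{proposition}

\begin{proof}
Use the construction of Section \ref{secA} with $k=2$ and $a=n-1$. Then $\dim Y=n$ and $Q=Y_1\cup Y_2\cong S^1\times S^n$.

\emph{Step 1: a field on $Y$ with a tube of periodic orbits.}
On $S^{n-2}\subset\R^{n-1}$, let $\p_y$ generate the rotation of the coordinates $(u_1,u_2)$. Since $n\ge4$, this rotation fixes $e=(0,\dots,0,1)$. Near $(0,e)\in S^1\times S^{n-2}$ use the coordinates $(u_1,\dots,u_{n-2},x)$.

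Join the points $(0,e)$ of the two boundary components of $Y$ by an embedded arc that is vertical in the collars. The arc has a tubular neighbourhood $[0,1]\times D^{n-1}$, of small radius, whose disc coordinates in both collars are the ones above, except that $x$ may have to be replaced by $-x$ at one end to match orientations. Rotation of the first two disc coordinates is generated by a field $\eta$ on this tube, and $\eta=\p_y$ in the collars.

Let $c\subset S^{n-2}$ be a circular orbit of $\p_y$ close to $e$. The annulus $\mathcal A=[0,1]\times c$ in the tube joins the two copies of $\{0\}\times c$ in $\p Y$. Near $\mathcal A$, the field $\eta$ generates a free circle action.

Choose a rotation invariant function $b\colon S^{n-2}\to[0,1]$ equal to $1$ near $c$ and to $0$ near the zeros of $\p_y$. Regard it as a function near $\p Y$, and extend it to $Y$ so that $b=1$ near $\mathcal A$. Define
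\[
\xi=(1-b)\p_x+b\,\p_y\ \text{ near }\p Y,\qquad \xi=\eta\ \text{ near }\mathcal A .
\]
These definitions are compatible, and $\xi$ is nowhere zero and tangent to $\p Y$. The complement of $\p Y\cup\mathcal A$ is connected, because $\mathcal A$ has codimension $n-2\ge2$. Since $\chi(Y)=0$, Hopf's theorem extends $\xi$ to a nowhere zero field on $Y$.

\emph{Step 2: a frame on $Q$.}
Define commuting $2$-frames by
\[
(X_1,X_2)=(\xi-b\,\p_{x_2},\ \p_{x_2})\ \text{ on }Y_1,\qquad
(X_1,X_2)=(\p_{x_1},\ \xi-b\,\p_{x_1})\ \text{ on }Y_2 .
\]
On $T^2\times S^{n-2}$ put $U=b\,(\p_y-\p_{x_1}-\p_{x_2})$. Near the boundaries, the two frames are $(\p_{x_1}+U,\p_{x_2})$ and $(\p_{x_1},\p_{x_2}+U)$ respectively.

Insert a cylinder $T^2\times S^{n-2}\times[0,1]$ at each of the two gluing hypersurfaces. This does not change $Q$. On each cylinder put
\[
(X_1,X_2)=\bigl(\p_{x_1}+\sigma U,\ \p_{x_2}+(1-\sigma)U\bigr),
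\]
where $\sigma$ is a function of the last coordinate, equal to $1$ near $Y_1$ and to $0$ near $Y_2$. These fields commute, because $\p_{x_1},\p_{x_2},\p_y$ commute and annihilate $b$ and $\sigma$. They are independent, because at each point either $U=0$ or $\p_{x_1},\p_{x_2},U$ are independent. We obtain a commuting $2$-frame on $Q$.

Put $Z=X_1+X_2$. Where $b=1$, we have $Z=\xi$ on $Y_1$ and $Y_2$, and $Z=\p_y$ on the cylinders. The four annuli
\[
\{x_2=0\}\times\mathcal A\subset Y_1,\qquad \{x_1=0\}\times\mathcal A\subset Y_2,\qquad \{(0,0)\}\times c\times[0,1]\ \text{ (twice)}
\]
join to form a closed surface $S$. On an invariant neighbourhood of $S$, the field $Z$ generates a free circle action. The orbit space of this neighbourhood is an orientable $n$-manifold, in which $S/S^1$ is an embedded circle. Principal circle bundles over a circle are trivial. So $S$ has a neighbourhood
\[
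S^1\times S^1\times\R^{n-1},\quad\text{with coordinates }(y,t,u),
\]
in which $Z=\p_y$ and $S=\{u=0\}$. The loop $\Gamma=\{y=0,\ u=0\}$ crosses $H$ exactly once, transversally. Hence it generates $\pi_1Q\cong\Z$.

\emph{Step 3: straightening the frame along $\Gamma$.}
We modify the commuting frame $(Z,X_2)$ in a compact part of this neighbourhood. There $X_2=\zeta_0+g\,\p_y$, where $\zeta_0$ is a nowhere zero vector field on $S^1\times\R^{n-1}$ and $g=g(t,u)$. Conversely, every field of this form makes a commuting frame with $Z$.

Since $\R^n\setminus\{0\}$ is simply connected, there is a smooth homotopy $\zeta_s$ of nowhere zero fields from $\zeta_0$ to $\zeta_1=\p_t$. Let $\lambda(u)\in[0,1]$ have compact support and equal $1$ near $0$. Replace $X_2$ by $\zeta_{\lambda(u)}+(1-\lambda(u))g\,\p_y$. The frame is now $(\p_y,\p_t)$ for small $|u|$. In that region replace it by
\[
\bigl(\cos\omega(u)\,\p_y+\sin\omega(u)\,\p_t,\ \ -\sin\omega(u)\,\p_y+\cos\omega(u)\,\p_t\bigr),
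\]
where $\omega$ has small support and equals $\pi/2$ near $0$. The result is a commuting frame on $Q$. It equals $(\p_t,-\p_y)$ on a tubular neighbourhood $S^1\times D^n$ of $\Gamma$, with disc coordinates $(y,u)$.

Identify $Q$ with $S^1\times S^n$ so that $\Gamma$ is homotopic to $S^1\times\{\mathrm{pt}\}$. Homotopic embedded circles in a manifold of dimension at least $4$ are isotopic. By uniqueness of tubular neighbourhoods, after an ambient isotopy the parametrized tube is
\[
(t,q)\mapsto(t,R(t)q),\qquad q\in D^n\subset S^n,
\]
for some smooth loop $R\colon S^1\to O(n)$. The same formula defines a diffeomorphism of $S^1\times S^n$. Pulling the frame back by it completes the proof.
\end{proof}

We borrow a term associated with Wilson's construction for flows \cite{Wi}. A \emph{plug of index $j$} consists of
\begin{itemize}
\item a compact manifold $W$;
\item a nowhere zero field $\zeta$ near $\p W$ whose index on $W$ is $j$;
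\item a commuting $2$-frame on $S^1\times W$ that equals $(\p_t,\zeta)$ near the boundary.
\end{itemize}

For even $n\ge4$, remove from $S^n$ a smaller open disc inside the hemisphere of Proposition \ref{standard}. Since $\zeta$ has no zero on the removed disc, we obtain a plug of index $\chi(S^n)=2$ with $W\cong D^n$.

For even $n\ge6$, multiply the plug $D^{n-2}$ by the closed orientable surface $\Sigma_2$ of genus two, giving all fields zero component along $\Sigma_2$. Indices are multiplicative, so $W=D^{n-2}\times\Sigma_2$ is a plug of index $2\chi(\Sigma_2)=-4$. This $W$ embeds in $\R^n$ with connected complement, as a tubular neighbourhood of $\Sigma_2\subset\R^3\subset\R^n$.

\begin{proof}[Proof of Theorem \ref{C}]
Write $\chi(B)=2i-4j$ with $i,j\ge0$, and with $j=0$ if $n=4$. In disjoint coordinate balls of $B$, embed $i$ plugs of index $2$ and $j$ plugs of index $-4$. The complement $B_0$ of their interiors is connected. The fields $\zeta$ given along $\p B_0$ have index $\chi(B)-2i+4j=0$ on $B_0$. By Hopf's theorem they continue smoothly to a nowhere zero field $\zeta$ on $B_0$.

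Trivialize the principal bundle near the plugs, and choose a connection that is the product connection there. Let $\p_{t_1},\dots,\p_{t_r}$ generate the $T^r$-action. Over $B_0$, these fields and the horizontal lift of $\zeta$ form a commuting $(r+1)$-frame. Over a plug $W$ the total space is $T^{r-1}\times(S^1\times W)$. There we use $\p_{t_1},\dots,\p_{t_{r-1}}$ followed by the frame of the plug, with $t=t_r$. The two definitions agree near $\p W$.
\end{proof}

\section{Proof of Corollary \ref{D}}

(1) Let $m=\dim M$. If $\chi(M)=0$, take $N=S^n$ with $n\ge3m$ even. By Theorem \ref{B},
\[
\rank(M\times N)\ge m+1>\rank M+\rank N .
\]
If $\chi(M)\neq0$, then $m$ is even and $\rank M=0$. Let $\Sigma=S^2$ if $\chi(M)>0$ and $\Sigma=\Sigma_2$ if $\chi(M)<0$. Then $N=S^1\times\Sigma$ has rank $1$ by Lemma \ref{upper}. The number $\chi(M\times\Sigma)$ is even and positive, so Theorem \ref{C} gives $\rank(M\times N)\ge2$.

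(2) The manifolds $S^2\times S^3$ and $S^3\times S^3$ are principal $T^1$- and $T^2$-bundles over $S^2\times S^2$, which has Euler characteristic $4$. By Theorem \ref{C} their ranks are at least $2$ and $3$. Theorem \ref{B} gives $\rank(S^3\times S^n)\ge n-5$. The claims follow, since $\rank S^3=1$ \cite{Li} and even-dimensional spheres have rank $0$.

(3) For $l\ge1$, apply Theorem \ref{C} to the Hopf bundle $S^{4l+3}\to\C P^{2l+1}$. Its base has Euler characteristic $2l+2$, so $\rank S^{4l+3}\ge2$. Conversely, $\rank S^3=1$, and for $n\not\equiv3\pmod 4$ the sphere $S^n$ does not have two everywhere independent vector fields at all \cite{Ad}. \qed

\end{document}
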